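\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Soliton resolution into two-component peakons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for all finite-energy solutions of the two-component Novikov system with nonnegative momenta. No smallness, additional decay or genericity is assumed. In every region $x>\sigma t$ with $\sigma>0$, the solution converges in $H^1\times H^1$ to a train of peakons with distinct speeds and constant phases. The two crests of a limiting peakon need not coincide, and we read off from the supports of the initial momenta exactly when they do. The resolution holds on the whole line if the logarithm of the ratio of the momenta has bounded variation. Without this condition, even smooth data arbitrarily close to a peakon can leave behind energy that no peakon carries.
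\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the long-time behavior of large solutions of the integrable two-component Novikov system \cite{Li}
\begin{equation}\label{sys}
\left\{\begin{aligned}
&m_t+(uvm)_x+vu_xm=0, && m=u-u_{xx},\\
&n_t+(uvn)_x+uv_xn=0, && n=v-v_{xx}.
\end{aligned}\right.
\end{equation}
For $v=u$ it becomes the Novikov equation \cite{HW,Nov}. Weak solutions are defined by
\begin{equation}\label{weak}
u_t+uvu_x+P_x*\big(\tfrac12u_x^2v+uu_xv_x+u^2v\big)+\tfrac12P*(u_x^2v_x)=0,
\end{equation}
where $P=\frac12e^{-|x|}$, together with the equation obtained by exchanging $u$ and $v$.

Peakons were discovered by Camassa and Holm \cite{CH}. Much of their importance comes from the expectation that a general solution breaks up into a train of them \cite{CHH,McK}. For the Camassa--Holm equation this was proved by Eckhardt and Teschl \cite{ET}, by inverse spectral theory for a self-adjoint problem; see also \cite{Eck}. A second line of work treats neighborhoods of peakons. Orbital stability of one peakon is due to Constantin and Strauss \cite{CoS}, and that of trains to El Dika and Molinet \cite{EM}. Molinet \cite{Mol} proved asymptotic stability by the rigidity method of Martel and Merle \cite{MM}. For the Novikov equation, asymptotic stability was obtained in \cite{CLWX,Pal1,Pal2}, and the finite multipeakons were computed in \cite{HLS}.

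Less is known for \eqref{sys}. Write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the inner product and the norm of $H^1(\R)$. The system conserves
\[
E_u=\|u\|^2,\qquad E_v=\|v\|^2,\qquad H=\ip uv,
\]
and it has the traveling waves
\begin{equation}\label{peakon}
(u,v)=\big(ae^{-|x-ct-x_0|},\,be^{-|x-ct-y_0|}\big),\qquad c=ab\,e^{-|x_0-y_0|}.
\end{equation}
We call such a peakon \emph{aligned} if $x_0=y_0$, and \emph{split} otherwise. He, Liu and Qu \cite{HLQ} proved orbital stability of aligned peakons, and of ordered, well separated trains of them, for nonnegative momenta. He, Li, Luo and Qu \cite{HLLQ} considered peakons with different phases, and proved asymptotic stability of peakons by a rigidity theorem for almost localized solutions. Chang and Szmigielski \cite{CS} treated the case where $m$ and $n$ are positive combinations of the same finitely many Dirac masses. They showed that the spectrum is positive and simple and that the peakons scatter. Global weak solutions are constructed in \cite{HQ,KR}. These results leave open what becomes of a general solution. We answer this question in the cone
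\[
Y=\{(u,v)\in H^1(\R)\times H^1(\R):\ m\ge0,\ n\ge0\}.
\]
Here $m$ and $n$ are Radon measures, possibly of infinite mass. The Cauchy problem is globally well posed in $Y$ (Proposition \ref{wp}). If one component vanishes the solution is stationary, so we assume throughout that $u_0\ne0$ and $v_0\neq0$.

A \emph{link} is a compact interval, possibly a point, with one endpoint in $\supp m$ and the other in $\supp n$. Let $N\in\{1,2,\dots,\infty\}$ be the supremum of the number of pairwise disjoint links. Define an operator $A$ on $H^1(\R)$ by
\begin{equation}\label{defA}
\ip{Af}{h}=\frac12\iint f(\min(x,y))\,h(\max(x,y))\,m(dx)\,n(dy).
\end{equation}
In the statements below, $N$ and $A$ refer to the initial data. Our first main result is the following.

\begin{theorem}\label{T1}
Let $(u,v)$ be the solution with data $(u_0,v_0)\in Y$. The nonzero spectrum of $A$ consists of $N$ algebraically simple eigenvalues $c_1>c_2>\dots>0$, and $\sum c_j=H/2$. There are $a_j,b_j>0$ and $x_j,y_j\in\R$, with $a_jb_je^{-|x_j-y_j|}=c_j$, such that for every finite $J\le N$ the remainders
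\[
\tilde u_J=u-\sum_{j=1}^Ja_je^{-|x-c_jt-x_j|},\qquad
\tilde v_J=v-\sum_{j=1}^Jb_je^{-|x-c_jt-y_j|}
\]
have the following properties as $t\to+\infty$.
\begin{itemize}
\item[(i)] For every $\sigma>c_{J+1}$, where $c_{N+1}=0$ if $N<\infty$,
\[
\|\tilde u_J(t)\|_{H^1(x>\sigma t)}+\|\tilde v_J(t)\|_{H^1(x>\sigma t)}\to0.
\]
\item[(ii)] With an absolute constant $C$,
\[
\limsup_{t\to\infty}\int_\R(|\tilde u_J|+|\partial_x\tilde u_J|)(|\tilde v_J|+|\partial_x\tilde v_J|)\,dx
\le C\Big(\|u_0\|\|v_0\|\sum_{j>J}c_j\Big)^{1/2}.
\]
\item[(iii)] $\|\tilde u_J(t)\|^2\to E_u-2\sum_{j\le J}a_j^2$ and $\|\tilde v_J(t)\|^2\to E_v-2\sum_{j\le J}b_j^2$.
\end{itemize}
\end{theorem}

By (i) and (ii), the velocity $uv$ always resolves on the whole line, in $W^{1,1}(\R)$. The symmetry $(t,x)\mapsto(-t,-x)$ gives the corresponding result for $t\to-\infty$.

The second result decides which peakons are split. Let $\nu(x)$ be the supremum of the number of disjoint links of $(m_0,n_0)$ contained in $(x,\infty)$, and set
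\[
\xi_0=+\infty,\qquad \xi_j=\sup\{x:\nu(x)\ge j\},\qquad G_j=(\xi_j,\xi_{j-1}).
\]
The interval $G_j$ may be empty. Since $\nu=j-1$ on it, it contains no link, so at most one of $m_0,n_0$ charges it.

\begin{theorem}\label{T2}
In Theorem \ref{T1}, $x_j<y_j$ if and only if $n_0(G_j)>0$, and $x_j>y_j$ if and only if $m_0(G_j)>0$. In particular, all the peakons are aligned when $\supp m_0=\supp n_0$.
\end{theorem}

It remains to ask whether the peakons carry all the energy. Let $\mathcal E$ be the closed span of the eigenfunctions of $A$ for the eigenvalues $c_j$.

\begin{theorem}\label{T3}
In the setting of Theorem \ref{T1} the following hold, as do the statements with the two components exchanged.
\begin{itemize}
\item[(i)] $0\le E_u-2\sum_ja_j^2\le\dist(u_0,\mathcal E)^2$. The second inequality is an equality if all the peakons are aligned.
\item[(ii)] If $m_0=e^{2\theta}n_0$ with $\theta$ of bounded variation on $\R$, then all the peakons are aligned and
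\begin{equation}\label{whole}
\lim_{J\to N}\ \lim_{t\to\infty}\big(\|\tilde u_J(t)\|+\|\tilde v_J(t)\|\big)=0,
\end{equation}
where $J=N$ if $N$ is finite.
\item[(iii)] If $N=\infty$ and $\inf\supp m_0<\eta:=\inf\supp n_0$, then \eqref{whole} fails, and
\[
E_u-2\sum_ja_j^2\ge\int_{-\infty}^\eta(u_0-u_{0x})^2\,dx>0.
\]
\end{itemize}
\end{theorem}

\begin{remark}
Let $m_0$ be a smooth bump supported on an interval, and let $n_0$ be a positive multiple of a small right translate of it. Then infinitely many peakons emerge. The leading one is split, the others are aligned, and part of $E_u$ is left behind. Such data can be arbitrarily close to an aligned peakon. Thus both the split peakons and the restriction to $x>\sigma t$ are necessary in Theorem \ref{T1}.
\end{remark}

The main obstacle is that $A$ is not self-adjoint and its real part is indefinite. As noted in \cite{CS}, the total positivity available for the Novikov equation does not apply directly. We use no inverse spectral theory. We first extend positivity and simplicity of the spectrum to arbitrary measures. An eigenfunction and the corresponding adjoint eigenfunction decay on opposite sides of the ray $x=c_jt$, and this forces a share $2c_j$ of $H$ to stay near that ray. The trace formula shows that these shares exhaust $H$. Monotonicity and rigidity, in the spirit of \cite{MM,EM,Mol,HLQ,HLLQ}, then identify what travels along each ray. Theorem \ref{T2} rests on quantities that are monotone along characteristics; one-sided quantities of this kind are used for scalar equations in \cite{Mol,CQ}. Theorem \ref{T3}(ii) follows from a resolvent bound obtained on nodal intervals.

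Section 2 contains the Cauchy theory and the monotone quantities, and Section 3 treats the spectral problem. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 4, 5 and 6.

\section{Preliminaries}

Every definition and statement for $u$ has a counterpart with the components exchanged, which we use without comment. The positive constants $C,\delta$ may depend on the solution and on fixed indices, but not on time. Set
\[
K_+f(x)=\int_x^\infty e^{x-y}f(y)\,dy,\qquad K_-f(x)=\int_{-\infty}^xe^{y-x}f(y)\,dy.
\]
For $(u,v)\in Y$ we have $u=P*m$, and $\int f\,dm=\ip fu$ for $f\in H^1$. The functions
\[
R_u=u+u_x=K_+m,\qquad L_u=u-u_x=K_-m
\]
are nonnegative, and
\begin{equation}\label{RL}
e^{-x}R_u\ \text{is nonincreasing},\qquad e^xL_u\ \text{is nondecreasing}.
\end{equation}
In particular $|u_x|\le u$, $u(y)\ge e^{-|x-y|}u(x)$ and $m([x,x+1])\le Cu(x)$. Hence, for every Borel set $B$,
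\begin{equation}\label{tail}
\|P*(1_Bm)\|^2\le\int_Bu\,dm\le C\int_{\dist(x,B)\le1}u^2\,dx.
\end{equation}
This also controls $\int_B|f|\,dm\le\|f\|\,\|P*(1_Bm)\|$.

A sequence in $Y$ \emph{converges locally} if it is bounded in $H^1\times H^1$ and converges locally uniformly. The momenta then converge vaguely. The first derivatives converge in $L^2_{loc}$, and also at every point that is not an atom of the limiting momenta. Bounded sequences have locally convergent subsequences. \emph{Strong} convergence means convergence in $H^1\times H^1$.

By a \emph{multipeakon} we mean a pair with $m=\sum_{i=1}^Nm_i\delta_{p_i}$ and $n=\sum_{i=1}^Nn_i\delta_{p_i}$, where $N<\infty$, $p_1<\dots<p_N$ and all $m_i,n_i>0$. Truncation using \eqref{tail}, followed by discretization or mollification, shows that multipeakons are strongly dense in $Y$, and so are pairs with momenta in $C_c^\infty$.

Let $D=\partial_t+uv\partial_x$, $Q_u^+=K_+(R_u^2R_v)$ and $Q_u^-=K_-(L_u^2L_v)$. Since $P*=\frac12(K_++K_-)$, $P_x*=\frac12(K_+-K_-)$ and $K_\pm(1\mp\partial_x)=1$, equation \eqref{weak} is equivalent to
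\begin{equation}\label{Du}
Du=\tfrac14(Q_u^--Q_u^+).
\end{equation}
The characteristics are defined by $q_t=(uv)(t,q)$, $q(0,x)=x$, and we call $x$ the label. For smooth solutions \eqref{sys} gives
\begin{equation}\label{lag}
m(t,q)\,q_x=m_0\exp\Big(-\int_0^t(vu_x)(s,q(s,x))\,ds\Big).
\end{equation}

The next proposition follows the scheme of Constantin and Molinet \cite{CM}; see also \cite{HQ}. We include the proof because we need infinite masses and local convergence.

\begin{prop}\label{wp}
For each datum in $Y$ there is a unique weak solution in $C(\R;Y)$. It conserves $E_u$, $E_v$ and $H$. Local, respectively strong, convergence of data implies local, respectively strong, convergence at each time. For every Borel set $B$,
\begin{equation}\label{mass}
\int_Be^{-|q(t,x)-x|}\,m_0(dx)\le m(t)(q(t,B))\le\int_Be^{|q(t,x)-x|}\,m_0(dx).
\end{equation}
\end{prop}

\begin{proof}
First let $m_0,n_0\in C_c^\infty$. By \cite[Theorem 2.1]{HLQ}, the system is locally well posed in $H^s\times H^s$ for $s\ge3$, and $E_u,E_v,H$ are conserved. By \eqref{lag} the momenta stay nonnegative and compactly supported. So $u,u_x,v,v_x$ are bounded, and $m,n$ are bounded on bounded time intervals. The successive $x$-derivatives of $(m,n)$ then solve linear transport systems with bounded coefficients and sources. Thus the solution is global and smooth. Since $|vu_x|\le uv$, \eqref{lag} implies \eqref{mass}.

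Next take two weak solutions with values in a bounded subset of $Y$, continuous in time for local convergence. By \eqref{Du} and its $x$-derivative, $z=(u,u_x,v,v_x)$ satisfies $z_t+(uvz)_x=F(z)$, where $F$ is a sum of cubic polynomials in $z$ and of $K_\pm$ applied to such polynomials. The difference $\zeta=z-\bar z$ of the two solutions satisfies
\[
\zeta_t+(uv\zeta)_x=F(z)-F(\bar z)-\big((uv-\bar u\bar v)\bar z\big)_x.
\]
Let $\omega=e^{-|x|/2}$. The operators $K_\pm$ are bounded on $L^1(\omega\,dx)$. On each unit interval the variation of $\bar z$ is at most $C$, and $\sup|uv-\bar u\bar v|\le C\int|\zeta|$. So the right side is a measure whose $\omega$-weighted mass is at most $C\int\omega|\zeta|$. Since $uv$ is bounded and Lipschitz, Duhamel's formula along the flow and Gronwall's lemma give
\[
\int\omega|\zeta(t)|\,dx\le e^{C|t|}\int\omega|\zeta(0)|\,dx.
\]
This proves uniqueness and local continuity, and gives existence by approximation with smooth data. By lower semicontinuity $\|u(t)\|\le\|u_0\|$. Uniqueness allows us to restart at time $t$, which gives the opposite inequality. Convergence of the norms now yields strong continuity in time and in the data. Conservation of $H$ and \eqref{mass} pass to the limit, because the flows converge locally uniformly.
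\end{proof}

By \eqref{mass}, the flow transports supports and atoms. A label and its characteristic are called \emph{regular} if the label is not an atom of $m_0+n_0$. Define
\[
\mathcal N_u^+=\int_x^\infty R_u^2\,dy,\qquad \mathcal N_u^-=\int_{-\infty}^xL_u^2\,dy,\qquad
\mathcal J_u=\mathcal N_u^+-\mathcal N_u^-+\tfrac12(R_u^2-L_u^2).
\]
These functions are bounded uniformly in $(t,x)$.

\begin{lemma}\label{mono}
Every solution in $Y$ satisfies
\begin{equation}\label{energy}
(u^2+u_x^2)_t+\big(uv(u^2+u_x^2)+\tfrac12u(Q_u^++Q_u^-)\big)_x=0.
\end{equation}
Along every characteristic, \eqref{Du} holds and $D\mathcal N_u^\pm=\pm uQ_u^\pm$. Along every regular characteristic, $R_u$ and $L_u$ are uniformly Lipschitz in time, and
\begin{equation}\label{DJ}
D\mathcal J_u\ge uv\,L_uR_u.
\end{equation}
\end{lemma}

\begin{proof}
For smooth solutions, differentiating \eqref{Du} gives
\[
DR_u=\tfrac12(vL_uR_u-Q_u^+),\qquad DL_u=\tfrac12(Q_u^--vL_uR_u).
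\]
With $\partial_xQ_u^+=Q_u^+-R_u^2R_v$ and $\partial_xQ_u^-=L_u^2L_v-Q_u^-$, we obtain
\[
(R_u^2)_t+(uvR_u^2+uQ_u^+)_x=0,\qquad (L_u^2)_t+(uvL_u^2+uQ_u^-)_x=0.
\]
These identities imply \eqref{energy}, the formula for $D\mathcal N_u^\pm$, and
\[
D\mathcal J_u=uvL_uR_u+\tfrac12(L_uQ_u^++R_uQ_u^-).
\]
Their time-integrated forms pass to the limit by Proposition \ref{wp}.
\end{proof}

\section{The spectral problem}

\subsection{The operator and its characteristic function}
By \eqref{defA}, $\|A\|\le\|u\|\|v\|$ and
\begin{equation}\label{real}
A+A^*=\tfrac12\big(u\ip v\cdot+v\ip u\cdot\big).
\end{equation}
The reproducing kernel of $H^1$ is $P(x-y)$. The product
\[
P\big(\min(x,y)-\min(x',y')\big)\,P\big(\max(x,y)-\max(x',y')\big)
\]
equals either $P(x-x')P(y-y')$ or $P(x-y')P(y-x')$. Integrating it shows that $A$ is Hilbert--Schmidt, with $\|A\|_{HS}^2\le\frac14(E_uE_v+H^2)$.

Strong convergence $(u_k,v_k)\to(u,v)$ implies $A_k\to A$ in norm. Indeed, if $f_k\rightharpoonup f$ and $h_k\rightharpoonup h$ in $H^1$, then $\ip{A_kf_k}{h_k}\to\ip{Af}h$ by locally uniform convergence and \eqref{tail}.

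Let $W$ be the image of the measure $\frac14e^{-|x-y|}m(dx)n(dy)$ under
\[
(x,y)\mapsto I=[I^-,I^+]=[\min(x,y),\max(x,y)].
\]
Its support is the set of links, and its mass is $H/2$. Put $g(x)=\max(1-e^{-2x},0)$, $e_0=f_0=1$, and for $p\ge1$
\begin{equation}\label{coef}
\begin{aligned}
e_p&=\int\prod_{i<p}g(I_{i+1}^--I_i^+)\,W(dI_1)\cdots W(dI_p),\\
f_p(x)&=\int g(x-I_p^+)\prod_{i<p}g(I_{i+1}^--I_i^+)\,W(dI_1)\cdots W(dI_p).
\end{aligned}
\end{equation}
Let $e_p^<(x)$ and $e_p^>(x)$ denote $e_p$ with all links restricted to $(-\infty,x)$ and to $(x,\infty)$, respectively. Only ordered disjoint links contribute. Thus $0\le f_p\le e_p^<\le e_p\le(H/2)^p/p!$, and $e_p>0$ if and only if $p\le N$. Define the entire functions of $\lambda$
\[
\Delta(\lambda)=\sum_p(-\lambda)^pe_p,\qquad \psi(x,\lambda)=e^x\sum_p(-\lambda)^pf_p(x).
\]
We have $|\psi|+|\psi_x|\le 4e^{|\lambda|H/2}e^x$. Local convergence in $Y$ implies vague convergence of $W$. Under strong convergence the total masses converge too, and so $\Delta$ and $\psi$ converge locally uniformly.

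The series for $\psi$ is the Volterra series for the solution of
\begin{equation}\label{ode}
\psi-\psi_{xx}=\tfrac\lambda2(\beta m+\alpha n),\qquad
\alpha=\int_{-\infty}^x\psi\,dm,\quad \beta=\int_{-\infty}^x\psi\,dn,
\end{equation}
with $\psi\sim e^x$ at $-\infty$. At atoms, $\alpha$ and $\beta$ take their mean values. This is the spectral problem of \cite{Li,CS}. Since $g+g'/2=1_{x>0}$, away from atoms
\[
\Delta^<:=\sum_p(-\lambda)^pe_p^<=\tfrac12e^{-x}(\psi+\psi_x).
\]

Suppose that the momenta have compact support. Then $Af$ makes sense for every continuous $f$, and
\begin{equation}\label{jost}
\psi-\lambda A\psi=\Delta(\lambda)e^x.
\end{equation}
Conversely, an eigenfunction for the eigenvalue $1/\lambda$ solves \eqref{ode} and is a multiple of $e^x$ near $-\infty$, so it is a multiple of $\psi$. Hence, in this case, the nonzero eigenvalues of $A$ are the reciprocals of the zeros of $\Delta$.

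\begin{lemma}\label{lax}
For every solution in $Y$, the function $\Delta$ is conserved, and each $e_p^>$ is nondecreasing along regular characteristics. If the momenta are in $C_c^\infty$ and $\Delta(\lambda)=0$, then $e^{-t/\lambda}\ip\psi u$ and $e^{-t/\lambda}\ip\psi v$ are constant.
\end{lemma}

\begin{proof}
By approximation we may assume that the momenta are in $C_c^\infty$. With $\chi=\psi_x$ and $w=uv_x-u_xv$, the time part of the Lax pair of \cite{Li,CS} takes the form
\begin{align*}
D\psi&=\tfrac12(uv)_x\psi+\tfrac12(v\alpha+u\beta),\\
D\chi&=(uv+u_xv_x)\psi-\tfrac12(uv)_x\chi+\tfrac12(v_x\alpha+u_x\beta),\\
D\alpha&=\tfrac12w\alpha+\lambda^{-1}(u_x\psi-u\chi+\alpha),\\
D\beta&=-\tfrac12w\beta+\lambda^{-1}(v_x\psi-v\chi+\beta).
\end{align*}
Indeed, by \eqref{sys} and $\partial_xD=(D+(uv)_x)\partial_x$, the differences of the two sides solve the same first order system in $x$ as $(\psi,\chi,\alpha,\beta)$. They vanish to the left of the supports, and therefore everywhere. The first two equations give
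\[
4e^xD\Delta^<=-R_uR_v(\chi-\psi)-R_v(e^xL_u\Delta^<-\alpha)-R_u(e^xL_v\Delta^<-\beta).
\]
Each of the three brackets has nonnegative coefficients as a series in $-\lambda$, because $f_p$ is nondecreasing in $x$ and $f_p\le e_p^<$. Thus $De_p^<\le0$, and the symmetry $(t,x)\mapsto(-t,-x)$ gives $De_p^>\ge0$.

To the right of the supports we have $R_u=R_v=w=0$ and $\Delta^<=\Delta$, so $\Delta$ is conserved. If $\Delta(\lambda)=0$, then also $\chi=-\psi$ there, and so $\alpha_t=\alpha/\lambda$ and $\beta_t=\beta/\lambda$.
\end{proof}

\subsection{Positivity and simplicity of the spectrum}
If $A\psi=c\psi$ with $c>0$ and $\psi\neq0$ real, then \eqref{real} gives
\begin{equation}\label{nonzero}
\ip\psi u\ip\psi v=2c\|\psi\|^2>0.
\end{equation}
The next lemma is essentially due to Chang and Szmigielski \cite{CS}, who adapted Moser's deformation argument \cite{Mos}. We give a short proof, whose first step follows their idea.

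\begin{lemma}\label{finite}
For a multipeakon, $\Delta$ has $N$ simple zeros $0<\lambda_1<\dots<\lambda_N$, and $(-1)^{j-1}\ip{\psi(\cdot,\lambda_j)}v>0$.
\end{lemma}

\begin{proof}
By \eqref{mass} the solution remains a multipeakon. Its masses are bounded, and
\[
e_N=\prod_i\frac{m_in_i}4\prod_{i<N}g(p_{i+1}-p_i)
\]
is conserved, so the masses are also bounded below. Applying \eqref{DJ} to a characteristic between $p_i$ and $p_{i+1}$ shows that $e^{-3(p_{i+1}-p_i)}$ is integrable in time. Hence all the gaps tend to infinity along some sequence of times. Along a subsequence, $\Delta=\lim\prod_i(1-\lambda m_in_i/4)$. Thus all the zeros are positive.

Let $B(\lambda)=\int\psi\,dn$. By \eqref{coef}, replacing $m_N$ by $m_N+\varepsilon$ changes $\Delta$ into $\Delta-\frac14\varepsilon\lambda e^{-p_N}B$. This polynomial has only real zeros for small $\varepsilon$ of either sign. By \eqref{nonzero}, $B$ does not vanish at any zero of $\Delta$. A multiple zero would therefore produce nonreal zeros for one sign of $\varepsilon$. So the zeros are simple.

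The set of multipeakons with $N$ atoms is connected, so it suffices to find the sign of $B(\lambda_j)$ for one of them. The case $N=1$ is clear. To a multipeakon with $N-1$ atoms, add on the right an atom with $m_N=n_N=\varepsilon$, and let $\varepsilon\to0$. The first $N-1$ zeros converge to the old ones and keep their signs of $B$. Since $e_N$ is of order $\varepsilon^2$, the last zero is of order $\varepsilon^{-2}$. Now $B=B^0+\varepsilon\psi(p_N,\lambda)$, where $B^0$ has degree $N-2$ and $\psi(p_N,\lambda)$ has degree $N-1$, with leading sign $(-1)^{N-1}$. Neither polynomial depends on $\varepsilon$, so the second term dominates at $\lambda_N$. This completes the induction.
\end{proof}

\begin{prop}\label{spec}
For $(u,v)\in Y$, the nonzero spectrum of $A$ consists of $N$ algebraically simple eigenvalues $c_1>c_2>\dots>0$, and
\begin{equation}\label{trace}
\Delta(\lambda)=\prod_j(1-c_j\lambda),\qquad \sum_jc_j=H/2.
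\end{equation}
The function $\psi_j=\psi(\cdot,1/c_j)$ is an eigenfunction for $c_j$. Both $c_j$ and $\psi_j\in H^1$ are continuous under strong convergence.
\end{prop}

\begin{proof}
Approximate $(u,v)$ strongly by multipeakons. By Hurwitz's theorem the zeros of $\Delta$ are positive. The rank of each approximating operator $A_k$ is at most the number of its atoms, so its nonzero eigenvalues are algebraically simple by Lemma \ref{finite}. Isolated eigenvalues, counted with algebraic multiplicity, are continuous under norm convergence. Hence the nonzero eigenvalues of $A$ are the reciprocals of the zeros of $\Delta$, with the same multiplicities.

Let $\lambda^k\to\lambda$ be zeros of the approximating functions, and let $\psi^k$ be the corresponding solutions. The sequence $\psi^k/\|\psi^k\|$ is precompact in $H^1$, because $A_k\to A$ and $A$ is compact. Also $\psi^k\to\psi(\cdot,\lambda)\not\equiv0$ locally uniformly. It follows that $\psi^k\to\psi(\cdot,\lambda)$ in $H^1$, and that the limit is an eigenfunction. If $\lambda$ were a multiple zero, two consecutive zeros of the approximants would tend to it. The alternating signs in Lemma \ref{finite} would then force $\ip{\psi(\cdot,\lambda)}v=0$, contrary to \eqref{nonzero}. This proves simplicity. The same compactness argument proves the continuity statement.

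By Fatou's lemma $\sum c_j\le H/2$. Hadamard's theorem gives $\Delta=e^{-\kappa\lambda}\prod(1-c_j\lambda)$, where the product has exponential type zero. It remains to show that $\Delta$ has type zero. Given $\varepsilon>0$, divide $\R$ into two half-lines and finitely many intervals $B_i$ of length less than $\varepsilon$, so that the links with left endpoint in the half-lines have mass less than $\varepsilon$. Let $w_i=W\{I^-\in B_i\}$. Two consecutive links with left endpoints in the same $B_i$ produce a factor $g\le2\varepsilon$ in \eqref{coef}. Therefore
\[
|\Delta(\lambda)|\le e^{\varepsilon|\lambda|}\prod_i\Big(1+\frac1{2\varepsilon}e^{2\varepsilon w_i|\lambda|}\Big)\le C_\varepsilon e^{\varepsilon(1+H)|\lambda|}.
\]
Thus $\kappa=0$. Comparing coefficients gives $\sum c_j=e_1=H/2$ and shows that there are exactly $N$ eigenvalues.
\end{proof}

Reflection in $x$ preserves $\Delta$ and turns $A$ into $A^*$. It therefore provides eigenfunctions $\psi_j^*$ of $A^*$ with $\psi_j^*\sim e^{-x}$ at $+\infty$. For a solution, put $\varphi_j=e^{-c_jt}\psi_j$ and $\varphi_j^*=e^{c_jt}\psi_j^*$. Then
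\begin{equation}\label{decay}
|\varphi_j|+|\partial_x\varphi_j|\le Ce^{x-c_jt},\qquad
|\varphi_j^*|+|\partial_x\varphi_j^*|\le Ce^{-(x-c_jt)}.
\end{equation}

\begin{lemma}\label{const}
The numbers $\alpha_j=\ip{\varphi_j}u$, $\beta_j=\ip{\varphi_j}v$, $\ip{\varphi_j}{\varphi_l}$, $\|\varphi_j^*\|$ and $\ip{\varphi_j}{\varphi_j^*}$ do not depend on time. Moreover $\alpha_j\beta_j>0$ and $\ip{\varphi_j}{\varphi_j^*}\ne0$.
\end{lemma}

\begin{proof}
For $\alpha_j$ and $\beta_j$ use Lemma \ref{lax}, approximation and \eqref{nonzero}. By \eqref{real},
\[
2(c_j+c_l)\ip{\varphi_j}{\varphi_l}=\alpha_j\beta_l+\alpha_l\beta_j.
\]
The assertion on $\|\varphi_j^*\|$ follows by reflection. For compactly supported momenta, integrate \eqref{jost} against the measure $\mu=(1-\partial_x^2)\psi_j^*$. Since $\int e^x\,d\mu=2$, we get $(1-c_j\lambda)\int\psi\,d\mu=2\Delta(\lambda)$. Hence
\[
c_j\ip{\psi_j}{\psi_j^*}=-2\Delta'(1/c_j).
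\]
This identity extends to $Y$ by continuity. Its right side is conserved and nonzero.
\end{proof}

\section{Resolution into trains of peakons}

We fix a solution and write $\Omega_j(t,\rho)=[c_jt-\rho,c_jt+\rho]$. We call these intervals windows. A \emph{$j$-profile} is a local limit $(U,V)$ of $(u,v)(t_k,c_jt_k+\cdot)$ with $t_k\to+\infty$.

\subsection{Control of the positions}

\begin{lemma}\label{loc}
The only nonzero eigenvalue of a $j$-profile is $c_j$, and
\begin{equation}\label{share}
\lim_{\rho\to\infty}\limsup_{t\to\infty}\big|W_t\{I\subset\Omega_j(t,\rho)\}-c_j\big|=0.
\end{equation}
For each $\delta>0$ there are finite $J,\rho_0,T$ such that $uv\le\delta$ outside $\bigcup_{j\le J}\Omega_j(t,\rho_0)$ for $t\ge T$.
\end{lemma}

\begin{proof}
Let $(U,V)$ be a $j$-profile. Along a subsequence, $\varphi_j(t_k,c_jt_k+\cdot)$ converges weakly in $H^1$ to some $\Phi$. The convergence is strong in $H^1_{loc}$, since by \eqref{ode} the second derivatives are locally bounded measures. By \eqref{decay} and Lemma \ref{const}, the complement of $\Omega_j(t,\rho)$ contributes $O(e^{-\rho})$ to the nonzero constant $\ip{\varphi_j}{\varphi_j^*}$. Hence $\Phi\ne0$.

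Test the equation $A\varphi_j=c_j\varphi_j$ with translates of a compactly supported function. By \eqref{decay} we can pass to the limit in \eqref{defA}. So $c_j$ is an eigenvalue of the profile, and \eqref{trace} shows that the link measure of the profile has mass at least $c_j$. As this holds for all $j$-profiles, compactness gives
\[
\lim_{\rho\to\infty}\liminf_{t\to\infty}W_t\{I\subset\Omega_j(t,\rho)\}\ge c_j.
\]
Any finitely many windows are disjoint for large $t$, and the mass of $W_t$ is $\sum c_j$. This forces \eqref{share}. The link measure of a profile thus has mass exactly $c_j$, and \eqref{trace} leaves room for no other eigenvalue.

If the last assertion failed, there would be $t_k\to\infty$ and $z_k$ with $(uv)(t_k,z_k)>\delta$ and $|z_k-c_jt_k|\to\infty$ for every $j$. A local limit centered at $z_k$ would have two nonzero components, and hence a nonzero link measure. This contradicts \eqref{share} and \eqref{trace}.
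\end{proof}

We record a consequence for the integrals \eqref{coef}. As $t\to\infty$ and then $\rho\to\infty$, the terms with a link not contained in one of the first $J$ windows contribute at most $C\sum_{l>J}c_l+o(1)$. The terms with two links in the same window contribute $o(1)$, since every profile has $e_2=0$. The factor $g$ between ordered links in different windows tends to $1$. Therefore, along a sequence defining a $j$-profile with link measure $W_{U,V}$ and solution $\psi_{U,V}$,
\begin{align}
\varphi_j(t_k,c_jt_k+x)&\to\kappa_j\,\psi_{U,V}(x,1/c_j),\qquad \kappa_j=\prod_{l>j}\Big(1-\frac{c_l}{c_j}\Big)>0,\label{fac1}\\
e_j^>(t_k,c_jt_k+x)&\to c_1\cdots c_{j-1}\,W_{U,V}\{I\subset(x,\infty)\}.\label{fac2}
\end{align}
In \eqref{fac2} we assume that $x$ is not an atom of the profile.

\subsection{Monotonicity property}
The following almost monotonicity argument goes back to \cite{MM,EM}, and was applied to \eqref{sys} in \cite{HLQ}. Here we need a version in which only the product $uv$ is known to be small.

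\begin{lemma}\label{tight}
Let $J\le N$ be finite and let $\sigma>c_{J+1}$. Then
\begin{equation}\label{gaps}
\lim_{\rho\to\infty}\limsup_{t\to\infty}\int_{(\sigma t,\infty)\setminus\bigcup_{j\le J}\Omega_j(t,\rho)}(u^2+u_x^2+v^2+v_x^2)\,dx=0.
\end{equation}
There are $a_j,b_j>0$ such that every $j$-profile satisfies $\|U\|^2=2a_j^2$ and $\|V\|^2=2b_j^2$.
\end{lemma}

\begin{proof}
Let $\Psi(x)=(1+e^{-x/2})^{-1}$, so that $0<\Psi'\le e^{-|x|/2}$ and $P*\Psi'\le2\Psi'$. Set
\[
\mathcal F(t,z)=\int(u^2+u_x^2)\Psi(x-z)\,dx.
\]
Let $\ell(t)$ be an affine function whose slope $s>0$ is not an eigenvalue. The flux in \eqref{energy} is at most $C(u^3v+uP*(u^2v))$. We insert $uv\le\delta+C1_{\{uv>\delta\}}$ and use $2uP*u\le u^2+P*u^2$. This gives
\[
\frac d{dt}\mathcal F(t,\ell(t))\le(C\delta-s)\int u^2\Psi'(x-\ell)\,dx+C\int_{\{uv>\delta\}}\Psi'(x-\ell)\,dx.
\]
Choose $\delta=s/C$. By Lemma \ref{loc}, for $t\ge T$ the right side is bounded by a finite sum of terms $Ce^{-|\ell(t)-c_jt|/2}$. Suppose that $|\ell(t)-c_jt|\ge\rho$ for all $j$ and all $t\in[t_1,t_2]$, where $t_1\ge T$. Then
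\begin{equation}\label{almost}
\mathcal F(t_2,\ell(t_2))\le\mathcal F(t_1,\ell(t_1))+Ce^{-\rho/2},
\end{equation}
where $C$ and $T$ depend on $\ell$ only through $s$.

In particular $\Lambda(s)=\lim_{t\to\infty}\mathcal F(t,st)$ exists. If $s>c_1$, follow a line with slope in $(c_1,s)$ backward from $(t,st)$ to time $T$. By \eqref{almost} we get $\Lambda(s)=0$.

Now let $c_{j+1}<s<s_-<c_j<s_+<c_{j-1}$, with $c_0=\infty$. Follow the line of slope $s$ forward from $(t,c_jt-\rho)$ until it meets the ray of slope $s_-$. Follow the line of slope $s$ backward from $(t,c_jt+\rho)$ until it meets the ray of slope $s_+$, which happens at a time comparable to $t$. By \eqref{almost},
\begin{align*}
\liminf_{t\to\infty}\mathcal F(t,c_jt-\rho)&\ge\Lambda(s_-)-Ce^{-\rho/2},\\
\limsup_{t\to\infty}\mathcal F(t,c_jt+\rho)&\le\Lambda(s_+)+Ce^{-\rho/2}.
\end{align*}
When $z_2-z_1$ is large, $\mathcal F(t,z_1)-\mathcal F(t,z_2)\ge\frac14\int_{z_1}^{z_2}(u^2+u_x^2)\,dx$. So the energy in $[s_-t,s_+t]\setminus\Omega_j(t,\rho)$ is at most $Ce^{-\rho/2}+o(1)$. Taking finitely many such regions gives \eqref{gaps}. It also follows that $\|U\|^2=\Lambda(s_-)-\Lambda(s_+)$ for every $j$-profile. This number is positive by Lemma \ref{loc}.
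\end{proof}

\subsection{A rigidity property}
Rigidity theorems for almost localized solutions are proved in \cite{Mol,Pal1,CLWX,HLLQ}. The additional information $N=1$ allows a short argument. Its first step, the boundedness of the supports, follows Molinet's strategy.

\begin{prop}\label{rigid}
Let $(u,v)$ be a solution in $Y$ with $N=1$. Assume that for some $c>0$
\[
\lim_{\rho\to\infty}\sup_{t\in\R}\int_{|x-ct|>\rho}(u^2+u_x^2+v^2+v_x^2)\,dx=0.
\]
Then each of $m$ and $n$ is a single Dirac mass.
\end{prop}

\begin{proof}
\emph{Step 1.} The hypothesis and $|u_x|\le u$ show that $u$ and $v$ are bounded below on each strip $|x-ct|\le\rho$. They also attain their maxima in a fixed strip $|x-ct|\le\rho_0$. A maximum point of $u$ belongs to $\supp m$, since $u_{xx}=u>0$ elsewhere. So this strip contains a link at each time. As $N=1$, on each side of the strip one of the momenta vanishes. Therefore $uv\le Ce^{-|x-ct|}$.

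Take $\rho_1$ large, and consider a characteristic with $q(t_0)>ct_0+\rho_1$. For $t\le t_0$ it satisfies $q(t)-ct\ge\rho_1+c(t_0-t)/2$, and its total displacement is at most $1$. By \eqref{mass}, any momentum in a compact subset of $(ct_0+\rho_1,\infty)$ at time $t_0$ would leave a fixed positive mass in a fixed bounded set as $t\to-\infty$. This contradicts the hypothesis. By reflection we conclude that both supports lie in $[ct-\rho_1,ct+\rho_1]$ for all $t$.

\emph{Step 2.} We claim that if $p=\min\supp m_0<\min\supp n_0$, then $m_0$ is a Dirac mass. Otherwise there is a regular label $p'$ with
\[
p<p'<\min(\min\supp n_0,\ \max\supp m_0).
\]
Let $q<q'$ be the two characteristics. The quantity $\mathcal N_u^+(t,q')$ is positive and nondecreasing. By \eqref{RL} and Step 1 it is at most $CR_u(t,q')^2$. Using \eqref{RL} again, we get $R_u\ge\delta$ on $[q,q']$ for $t\ge0$. On this interval $v_x=v$, so $(uv)_x=vR_u\ge\delta'>0$. Hence $q'-q$ grows exponentially, contrary to Step 1.

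\emph{Step 3.} The claim also holds for right endpoints, and with $m,n$ exchanged. Suppose that $\min\supp m_0<\min\supp n_0$. Then $m_0$ is a Dirac mass, so $\max\supp n_0>\max\supp m_0$, and $n_0$ is a Dirac mass too. The same argument applies whenever the two minima or the two maxima differ. If the minima agree and the maxima agree, each of them is a one-point link. Since $N=1$, they coincide.
\end{proof}

\subsection{End of the proof of Theorem \ref{T1}}
The spectral assertions are Proposition \ref{spec}. By Proposition \ref{wp}, the solution issuing from a $j$-profile is, at time $s$, the local limit of $(u,v)(t_k+s,c_jt_k+\cdot)$. By Lemmas \ref{loc} and \ref{tight} it satisfies the hypotheses of Proposition \ref{rigid} with $c=c_j$. So every $j$-profile has the form
\[
(U_j,V_j)=\big(a_je^{-|x-x_j|},\,b_je^{-|x-y_j|}\big),\qquad a_jb_je^{-|x_j-y_j|}=c_j,
\]
where the last relation is \eqref{trace}. At this stage $x_j,y_j$ may depend on the profile, but $|y_j-x_j|$ does not. The set of $j$-profiles is the limit set of a continuous precompact curve, so it is connected. Hence $d_j=y_j-x_j$ does not depend on the profile either.

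We now show that $x_j$ is determined. Pass to a subsequence along which $l$-profiles exist for all $l\le j$, and consider the bounded vector
\[
Z(x)=\Big(\int_{-\infty}^x\varphi_j\,dm,\ \int_{-\infty}^x\varphi_j\,dn\Big)^T.
\]
We let $k\to\infty$ and then $\rho\to\infty$. By \eqref{decay}, $Z$ is negligible to the left of $\Omega_j$. By \eqref{tail} and \eqref{gaps}, its variation between the windows $\Omega_j,\dots,\Omega_1$ and to the right of $\Omega_1$ is negligible. We have $\psi_{U_j,V_j}=e^x$ for $x\le\max(x_j,y_j)$. So by \eqref{fac1} the increment of $Z$ across $\Omega_j$ tends to $2\kappa_j(a_je^{x_j},b_je^{y_j})^T$.

Let $l<j$, and let $(\alpha_-,\beta_-)^T$ be the limiting value of $Z$ just to the left of $\Omega_l$. By \eqref{defA}, any weak limit $\Phi$ of $\varphi_j(t_k,c_lt_k+\cdot)$ satisfies
\[
(c_j-A_l)\Phi=\tfrac12(\beta_-U_l+\alpha_-V_l),
\]
where $A_l$ is the operator of $(U_l,V_l)$. This equation determines $\Phi$, because $c_j\ne c_l$. The increment of $Z$ across $\Omega_l$ tends to $(\ip\Phi{U_l},\ip\Phi{V_l})^T$. So crossing $\Omega_l$ multiplies $Z$ by a matrix $S_l(c_j)$. By translation invariance this matrix depends only on $c_j,a_l,b_l,d_l$. Since $Z(+\infty)=(\alpha_j,\beta_j)^T$, we conclude that
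\begin{equation}\label{phase}
\binom{\alpha_j}{\beta_j}=2\kappa_je^{x_j}\,S_1(c_j)\cdots S_{j-1}(c_j)\binom{a_j}{b_je^{d_j}}.
\end{equation}
The left side is nonzero, so \eqref{phase} determines $x_j$. Thus there is only one $j$-profile, and $(u,v)(t,c_jt+\cdot)$ converges to it in $H^1_{loc}\times H^1_{loc}$. Together with \eqref{gaps} this proves (i). Expanding $\|u\|^2$ and $\|v\|^2$ then gives (iii).

For (ii), fix $\sigma\in(c_{J+1},c_J)$. Let $m^\flat,n^\flat$ be the restrictions of the momenta to $x<\sigma t$, and let $u^\flat=P*m^\flat$, $v^\flat=P*n^\flat$. By \eqref{tail}, \eqref{gaps} and the convergence in the windows, $\tilde u_J-u^\flat$ and $\tilde v_J-v^\flat$ tend to zero in $H^1$. By \eqref{share}, $\ip{u^\flat}{v^\flat}\to2\sum_{j>J}c_j$. The masses $m([i,i+1])$ have $\ell^2$ norm at most $C\|u\|$. Hence the Cauchy--Schwarz inequality gives
\[
\int u^\flat v^\flat\,dx=\frac14\iint(1+|x-y|)e^{-|x-y|}\,m^\flat(dx)\,n^\flat(dy)
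\le C\big(\|u\|\|v\|\ip{u^\flat}{v^\flat}\big)^{1/2}.
\]
Since $|u_x^\flat|\le u^\flat$ and $|v_x^\flat|\le v^\flat$, (ii) follows. \qed

\begin{remark}
For an aligned peakon,
\[
S_l(c)=1+\frac1{c-c_l}\begin{pmatrix}c_l&a_l^2\\ b_l^2&c_l\end{pmatrix},\qquad \det S_l(c)=\frac{c+c_l}{c-c_l}.
\]
When all the peakons are aligned, \eqref{phase} and $a_jb_j=c_j$ therefore give $a_j,b_j,x_j$ recursively from the spectral data at time zero.
\end{remark}

\section{Aligned and split peakons}

Let $z_j=\min(x_j,y_j)$. The link measure of the $j$-profile is a point mass $c_j$ at the interval between $x_j$ and $y_j$. By \eqref{fac2},
\begin{equation}\label{count}
\lim_{t\to\infty}e_j^>(t,c_jt+x)=\begin{cases}c_1\cdots c_j,&x<z_j,\\ 0,&x>z_j.\end{cases}
\end{equation}
Along the characteristic $q$ of a regular label $\eta$, the quantity $e_j^>$ is nondecreasing by Lemma \ref{lax}. At any time, it is positive if and only if $\nu(\eta)\ge j$. Since $e_j^>$ is nonincreasing in space, \eqref{count} gives
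\begin{equation}\label{sort}
\begin{aligned}
\nu(\eta)\ge j\ &\Longrightarrow\ \limsup_{t\to\infty}(q-c_jt)\le z_j,\\
\nu(\eta)<j\ &\Longrightarrow\ \liminf_{t\to\infty}(q-c_jt)\ge z_j.
\end{aligned}
\end{equation}

\begin{lemma}\label{nec}
If $x_j<y_j$, then $n_0(G_j)>0$.
\end{lemma}

\begin{proof}
Fix a nondegenerate compact interval $\Sigma\subset(x_j,y_j)$, and consider the strip $x-c_jt\in\Sigma$. By Theorem \ref{T1}(i) and \eqref{RL}, the following hold uniformly on the strip as $t\to\infty$. The functions $R_u,L_v$ tend to zero, and $u,v,L_u,R_v$ are bounded below. Moreover
\[
\mathcal J_u=2\int_x^\infty(u^2+u_x^2)\,dy-E_u+2uu_x\to4\sum_{l<j}a_l^2-E_u,
\]
and likewise $\mathcal J_v\to4\sum_{l\le j}b_l^2-E_v$.

Suppose that a regular characteristic stays in the strip during $[t_0,t_1]$. By \eqref{DJ}, $\int_{t_0}^{t_1}(R_u+L_v)\,dt=o(1)$ as $t_0\to\infty$, uniformly in $t_1$ and in the characteristic. By \eqref{RL} we have $Q_u^+\le CR_u$ and $Q_u^-\le CL_v$. So \eqref{Du} shows that $u$ changes by $o(1)$ along the characteristic. On the strip $u=a_je^{-(x-c_jt-x_j)}+o(1)$, and therefore $q-c_jt$ changes by $o(1)$ as well.

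It follows that a regular characteristic starting near the middle of the strip at a late time never leaves the strip. By \eqref{sort}, its label $\eta$ satisfies $\nu(\eta)<j$, so $\eta\ge\xi_j$. At a late time, $\supp n$ contains a point close to $c_jt+y_j$. Its label $\eta'$ lies in $\supp n_0$, and $\eta'>\eta$. If $j\ge2$, then \eqref{count} shows that $e_{j-1}^>$ is positive slightly to the right of this point, so $\eta'<\xi_{j-1}$. Hence $\eta'\in G_j$.
\end{proof}

\begin{lemma}\label{suf}
If $n_0(G_j)>0$, then $x_j<y_j$.
\end{lemma}

\begin{proof}
Let $q$ be a regular characteristic with label in $G_j$. By \eqref{sort}, $\liminf(q-c_jt)\ge z_j$, and if $j\ge2$ then $q-c_{j-1}t$ is bounded above for $t\ge0$. By Lemma \ref{loc}, for large $\rho_0$ and $t$ we have $uv<c_j/2$ between $\Omega_j(t,\rho_0)$ and $\Omega_{j-1}(t,\rho_0)$, and to the right of $\Omega_1(t,\rho_0)$. A characteristic that enters the region just ahead of $\Omega_j$ is thus caught by $\Omega_j$, and cannot leave it again on the right. So either $q-c_jt$ is bounded for $t\ge0$, or $j\ge2$ and $q-c_{j-1}t$ is bounded.

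In both cases $u$ and $v$ are bounded below along $q$. By Lemma \ref{mono}, $L_uR_u$ is integrable and Lipschitz along $q$, so it tends to zero. Since $L_u+R_u=2u$, exactly one of $L_u,R_u$ tends to zero, and that one is integrable. The same holds for $v$.

Suppose that $q-c_{j-1}t$ is bounded. Then the same is true for a regular characteristic $q'>q$ with label in $G_j$. If $R_u$ or $R_v$ tended to zero along $q'$, the links in $\Omega_{j-1}$ to the right of $q'$ would have vanishing mass. Only $j-2$ windows would remain to the right of $q'$, and the argument for \eqref{fac2} would give $e_{j-1}^>(t,q')\to0$. But this quantity is positive and nondecreasing. So $L_u,L_v\to0$ along $q'$. By \eqref{RL},
\begin{equation}\label{stretch}
(uv)_x=\tfrac12(R_uR_v-L_uL_v)
\end{equation}
is then bounded below by a positive constant on $[q,q']$ for large $t$. This is impossible, since $q'-q$ is bounded. Hence $q-c_jt$ is bounded for all regular labels in $G_j$.

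Choose regular labels $\eta<\eta'<\eta''$ in $G_j$ with $n_0((\eta',\eta''))>0$, and let $q,q',q''$ be their characteristics. By \eqref{RL},
\[
-uv_x\ge u\big(v-e^{q''-q'}R_v(t,q')\big)\quad\text{on }[q',q''].
\]
By \eqref{lag}, the minimum of the right side over $[q',q'']$ bounds the logarithmic growth rate of $n(t)((q',q''))$ from below. This bound passes from smooth solutions to all solutions in $Y$. If $R_v(t,q')\to0$, the mass would therefore grow exponentially, whereas it is bounded.

So $L_v(t,q')$ tends to zero and is integrable. The first property implies $\limsup(q'-c_jt)\le y_j$. By \eqref{RL} and \eqref{stretch}, $(uv)_x\ge-CL_v(t,q')$ on $[q,q']$, so the second property implies $q'-q\ge\delta$ for $t\ge0$. Hence
\[
z_j\le\liminf_{t\to\infty}(q-c_jt)\le y_j-\delta,
\]
which means that $x_j<y_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Apply Lemmas \ref{nec} and \ref{suf}, and then exchange the components. If the supports are equal, an open interval is charged by both momenta or by neither. Since $G_j$ contains no link, it is charged by neither.
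\end{proof}

\section{Resolution on the whole line}

Let $\Pi_J$ be the orthogonal projection onto the span of $\psi_1,\dots,\psi_J$. The first lemma reduces the question whether $u\in\mathcal E$ to a resolvent bound on a single ray.

\begin{lemma}\label{ray}
For $(u,v)\in Y$ and every $\tau>0$, we have $\dist(u,\mathcal E)\le\|(1+\tau A)^{-1}u\|$.
\end{lemma}

\begin{proof}
Let $\Pi^\perp$ be the projection onto $\mathcal E^\perp$. Set $u'=\Pi^\perp u$, $v'=\Pi^\perp v$ and $A'=\Pi^\perp A|_{\mathcal E^\perp}$. Since $\mathcal E$ is invariant under $A$,
\[
h:=(1+\tau A')^{-1}u'=\Pi^\perp(1+\tau A)^{-1}u.
\]
The adjoint of $A'$ is the restriction of $A^*$ to $\mathcal E^\perp$. It has no nonzero eigenvalue, because $\ip{\psi_j}{\psi_j^*}\ne0$. Taking the trace of the compression of \eqref{real} to the range of $\Pi_J$ gives $\ip{\Pi_Ju}{\Pi_Jv}=2\sum_{j\le J}c_j$. By \eqref{trace} it follows that $\ip{u'}{v'}=0$.

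By \eqref{real}, the operator $K=A'-\frac12u'\ip{v'}\cdot$ is real, skew-adjoint and Hilbert--Schmidt. With $\gamma=1-\frac\tau2\ip{v'}h$ we have
\[
1+\tau K=(1+\tau A')\big(1-\tfrac\tau2h\ip{v'}\cdot\big),\qquad (1+\tau K)h=\gamma u'.
\]
For a Hilbert--Schmidt operator $X$ with eigenvalues $\mu_i$, the regularized determinant is $\det_2(1+X)=\prod(1+\mu_i)e^{-\mu_i}$. It satisfies
\[
\det{}_2\big((1+X)(1+X')\big)=\det{}_2(1+X)\det{}_2(1+X')\,e^{-\operatorname{tr}XX'};
\]
see \cite[Chapter 9]{Sim}. Since $\det_2(1+\tau A')=1$, we obtain $\det_2(1+\tau K)=\gamma e^{\tau\ip{u'}{v'}/2}=\gamma$. The nonzero eigenvalues of $K$ come in pairs $\pm ik_l$, so
\[
\gamma=\prod_l(1+\tau^2k_l^2)\ge1+\tau^2\|K\|^2\ge\|1+\tau K\|.
\]
Therefore $\|u'\|\le\|h\|$, which proves the lemma.
\end{proof}

\begin{lemma}\label{nodal}
If $m=e^{2\theta}n$ and $M=\sup|\theta|+\operatorname{Var}\theta<\infty$, then
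\[
\|(1+\tau A)^{-1}u\|^2\le\frac{e^{2M}}{2\tau}\qquad\text{for all }\tau>0.
\]
\end{lemma}

\begin{proof}
Divide $[-k,k)$ into cells of length $1/k$, and concentrate the two masses of each cell at one of its points. This gives multipeakons converging strongly to $(u,v)$. Since the resolvents converge, it suffices to prove the bound for these multipeakons. Let $f=(1+\tau A)^{-1}u$ and
\[
X(z)=\frac\tau2\int_{-\infty}^zf\,dm,\qquad \Gamma(z)=1-\frac\tau2\int_{-\infty}^zf\,dn.
\]
If $z$ is a zero of $f$, or $z=+\infty$, we may test $(1+\tau A)f=u$ with $f1_{x<z}$. By \eqref{defA} this gives
\begin{equation}\label{XG}
\frac\tau2\int_{-\infty}^z(f^2+f_x^2)\,dx=X(z)\Gamma(z).
\end{equation}

Number from left to right the finitely many components of $\{f\ne0\}$ that contain atoms. On the $i$th component $f$ has one sign, so there $\int f\,dm=e^{2\theta_i}\int f\,dn$, where $\theta_i$ lies between the infimum and the supremum of $\theta$ on the corresponding cells. These groups of cells are disjoint and ordered. Since $\sum|\theta_{i+1}-\theta_i|$ is convex in each $\theta_i$, it is at most $\operatorname{Var}\theta$.

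The combination $e^{-\theta_i}X+e^{\theta_i}\Gamma$ has the same value $s_i$ at the two ends of the $i$th component. At $-\infty$ we have $(X,\Gamma)=(0,1)$, and by \eqref{XG} we have $X\Gamma\ge0$ at every endpoint. By induction $s_i>0$, both $X$ and $\Gamma$ are nonnegative at the endpoints, and
\[
s_1=e^{\theta_1},\qquad s_{i+1}\le e^{|\theta_{i+1}-\theta_i|}s_i.
\]
Thus $s_i\le e^M$ for all $i$, and $\frac\tau2\|f\|^2=X(\infty)\Gamma(\infty)\le\frac14e^{2M}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(i) Let $l\le J$. By \eqref{ode}, $2c_l\varphi_l=P*(\beta m+\alpha n)$, where $\alpha,\beta$ are now the primitives of $\varphi_lm$ and $\varphi_ln$. They satisfy $|\alpha|+|\beta|\le C\min(1,e^{x-c_lt})$. By \eqref{tail}, \eqref{gaps} and the convergence in the windows, the distance in $H^1$ from $\varphi_l(t)$ to
\[
\mathcal V_J(t)=\operatorname{span}\{e^{-|x-c_jt-x_j|},\ e^{-|x-c_jt-y_j|}:\ j\le J\}
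\]
tends to zero. The Gram matrix of the $\varphi_l$ is constant and invertible. So all unit vectors in the range of $\Pi_J(t)$ are uniformly close to $\mathcal V_J(t)$ for large $t$. By Theorem \ref{T1}(i), the squared norm of the projection of $u(t)$ onto $\mathcal V_J(t)$ tends to $2\sum_{j\le J}a_j^2$. By Lemma \ref{const}, $\|\Pi_J(t)u(t)\|$ is constant. Therefore
\begin{equation}\label{proj}
\|\Pi_Ju_0\|^2\le2\sum_{j\le J}a_j^2\le E_u.
\end{equation}
If the peakons are aligned, both spaces have dimension $J$, and the first inequality is an equality. Now let $J\to N$.

(ii) The supports are equal, so the peakons are aligned by Theorem \ref{T2}. Letting $\tau\to\infty$ in Lemmas \ref{ray} and \ref{nodal} gives $u_0\in\mathcal E$, and likewise $v_0\in\mathcal E$. Then \eqref{whole} follows from (i) and Theorem \ref{T1}(iii).

(iii) To the left of $q(t,\eta)=\inf\supp n(t)$ we have $L_v=0$, and hence $Q_u^-=0$. By Lemma \ref{mono}, $\mathcal N_u^-(t,q(t,\eta))$ is constant. Its value is $\int_{-\infty}^\eta(u_0-u_{0x})^2\,dx$, which is positive because $m_0$ charges $(-\infty,\eta)$. By Theorem \ref{T1}, $q(t,\eta)\le c_jt+O(1)$ for every $j$, so $q(t,\eta)=o(t)$. For $\sigma\in(c_{J+1},c_J)$ we conclude that
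\[
E_u-2\sum_{j\le J}a_j^2=\lim_{t\to\infty}\int_{-\infty}^{\sigma t}(u^2+u_x^2)\,dx\ge\mathcal N_u^-(0,\eta),
\]
since $\mathcal N_u^-=\int_{-\infty}^x(u^2+u_x^2)\,dy-u^2$. Letting $J\to\infty$ completes the proof.
\end{proof}

\begin{remark}
Consider any multipeakon with $J$ atoms, not necessarily ordered by speed or well separated. By Lemmas \ref{ray} and \ref{nodal}, both of its components lie in the range of $\Pi_J$. Let $\varepsilon>0$. By Proposition \ref{spec} and \eqref{proj}, all sufficiently close data in $Y$ have their first $J$ speeds within $\varepsilon$ of those of the multipeakon, and satisfy $c_{J+1}<\varepsilon$ and $\lim_{t\to\infty}(\|\tilde u_J\|+\|\tilde v_J\|)<\varepsilon$. By Theorem \ref{T1}, the solution converges to a train of $J$ peakons in $H^1(x>\varepsilon t)$.
\end{remark}

\end{document}
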